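\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\title{Hybrid Networks: Small Quantum Computers\\ Do Not Add Up to a Large One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\oi}{\{0,1\}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\Lock}{\textsc{Lock}}
\newcommand{\For}{\textsc{For}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\algo}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator*{\expt}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\maketitle

\begin{abstract}
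We study networks of quantum processors joined by classical links. A network is \emph{$(S,D)$-limited} if each processor shrinks to $S$ qubits at least once in every $D$ rounds of quantum queries. The number of processors, their peak width and all classical resources are unrestricted. We prove the following.
\begin{itemize}
\item Relative to a \emph{random} oracle, for all sufficiently large polynomials $S$ and $D$, there is a publicly verifiable search problem that no $(S,D)$-limited network solves with polynomially many queries. It becomes easy when either $S$ or $D$ is multiplied by a constant. A single classical message therefore certifies that one processor was wide and deep at the same time.
\item There is a decision problem that one circuit solves with $\bigo(S)$ qubits and $\bigo(D)$ rounds, but that is exponentially hard for $(S,D)$-limited networks.
\item Both results come from a lifting theorem. An explicit gadget $\Lock$ can be evaluated in superposition with $\bigo(S)$ qubits and $\bigo(D)$ rounds. Yet for \emph{every} problem $f$, a $T$-query $(S,D)$-limited network for $f\circ\Lock$ yields a classical algorithm for $f$ with $\bigo(T^5)$ queries.
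\end{itemize}
\end{abstract}

\section{Introduction}

Suppose that large quantum computers stay out of reach while small ones become plentiful. Can many small ones, coordinated classically, do the work of a large one? Jozsa~\cite{Joz06} conjectured that they can if ``small'' means polylogarithmic depth. Sun and Zheng~\cite{SZ19} conjectured that they cannot if ``small'' means size $n^\alpha$ for a fixed $\alpha$, and they introduced hybrid decision trees to study this in the query model.

In both conjectures a small device is measured completely after each use, and only one of its resources is bounded. A real network could do more. Its processors could keep their states while exchanging messages. Each could alternate between long narrow computations and short wide ones. Their total number of qubits could far exceed that of the machine they imitate. This leads to a more demanding question.

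\begin{question}\label{q:main}
Is there an efficiently checkable problem that can be solved only if some single processor keeps many qubits coherent for a long time?
\end{question}

Any unconditional positive answer would separate complexity classes that we cannot yet separate. We answer it positively relative to a random oracle, with bounds that are tight up to constant factors in both width and duration.

\paragraph{Earlier work on depth.}
Chia, Chung and Lai~\cite{CCL23} and Coudron and Menda~\cite{CM20} refuted Jozsa's conjecture relative to structured oracles, and Hasegawa and Le Gall~\cite{HL22} sharpened the resulting hierarchy. The work closest to ours is by Arora et al.~\cite{ACC23}. They composed the search problem of Yamakawa and Zhandry~\cite{YZ24} with a sequential hash to certify quantum depth relative to a random oracle, even against $\cc{BPP}^{\cc{QNC}^{\cc{BPP}}}$. For hybrid decision trees, Ambainis, Gily\'en and Kokainis~\cite{AGK26} recently proved tight bounds for estimation problems and two-level AND-OR trees. These lower bounds concern processors of bounded coherent depth. They do not apply to a narrow processor that stays coherent indefinitely.

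\paragraph{Earlier work on width.}
Hao, Huang and Liu~\cite{HHL26} proved that a problem with short output can require quantum space, and Gao, Ji and Xie~\cite{GJX26} did so for a total Boolean function. Their gaps are polynomial, and their space bounds include classical memory. The proofs of quantum memory of Hhan et al.~\cite{HMOY25} are interactive and rely on lattice assumptions. On the algorithmic side, circuit cutting~\cite{PHOW20,PS24} distributes a large circuit over classically linked processors, at a cost exponential in the number of cuts. Our results show that no black-box method can make the overhead polynomial.

\subsection{Computation model}

The input $X$ is a table whose cells hold $n$-bit words. The query operator is
\[
O_X\ket{\alpha}\ket{b}=\ket{\alpha}\ket{b\oplus X(\alpha)},
\]
and an address $\alpha$ that names no cell returns $0$. Our lower bounds also hold for queries to single bits, since one can pad the answer qubit with $n-1$ qubits in the state $\ket{+}$.

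\paragraph{Hybrid network.}
A \emph{hybrid network} is a finite rooted tree together with a finite set of \emph{processors}. At a node $v$, processor $p$ has a finite-dimensional Hilbert space $\Hs_{v,p}$, which is one-dimensional at the root. Each internal node is owned by one processor $p$ and acts only on its space. There are two kinds of internal node.
\begin{itemize}
\item A \emph{measurement node} $v$ has an operator $K_u:\Hs_{v,p}\to\Hs_{u,p}$ for each child $u$, with $\sum_u K_u^\dagger K_u=I$. This covers unitaries, fresh qubits, coin flips and measurements. A discarded qubit is measured.
\item A \emph{query node} has one child. A \emph{quantum} query applies $O_X$ to two registers. A \emph{classical} query has a fixed address $\alpha$ and adds $X(\alpha)$ to a register.
\end{itemize}
Leaves are labeled with outputs. Let $\psi_{v,p}(X)$ be the vector obtained by applying the operators of $p$ on the path to $v$, and let $\psi_v(X)=\bigotimes_p\psi_{v,p}(X)$. The node $v$ is reached with probability $\nm{\psi_v(X)}^2$. The \emph{cost} is the maximal number of query nodes on a path. Every operation may depend on all earlier outcomes, so classical memory, communication and computation are free.

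\paragraph{Limited networks.}
The quantum query nodes are partitioned into \emph{rounds}. A round is a chain of consecutive quantum query nodes that have the same owner and act on pairwise disjoint registers. For each processor $p$, some measurement nodes, including the root, are designated as its \emph{checkpoints}. The network is \emph{$(S,D)$-limited} if the following hold for every $p$.
\begin{enumerate}[label=(\roman*)]
\item $\dim\Hs_{v,p}\le 2^S$ at every checkpoint $v$ of $p$.
\item On every path, $p$ performs at most $D$ rounds between one of its checkpoints and the next one, or the leaf if there is no next one.
\end{enumerate}
Classical queries count toward the cost but not toward $D$. We write $\mathrm{Q}_{S,D}(f)$ for the least cost of an $(S,D)$-limited network computing $f$ with error at most $1/3$.

A hybrid decision tree with $q$-query subroutines is $(0,q)$-limited. The computations in Jozsa's conjecture, and those of $\cc{BPP}^{\cc{QNC}^{\cc{BPP}}}$, are $(0,D)$-limited for a polylogarithmic $D$. Any number of classically linked $S$-qubit computers form an $(S,1)$-limited network.

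\subsection{Results}\label{sec:results}

Our main result answers Question~\ref{q:main}. Here $\kappa$ is a security parameter, and probabilities include the choice of the oracle.

\begin{theorem}\label{thm:rom}
There is a polynomial $\pi$ with the following property. For all polynomials $S(\kappa),D(\kappa)\ge\pi(\kappa)$, there is a search problem relative to a uniformly random oracle, with addresses and words of length at most $\pi(\kappa)$, such that:
\begin{enumerate}[label=(\roman*)]
\item a deterministic classical polynomial-time oracle algorithm verifies solutions;
\item a polynomial-time quantum algorithm with one processor finds a solution except with negligible probability, uses $\bigo(S)$ qubits, and is $(S,\bigo(D))$-limited;
\item every $(S,D)$-limited network of polynomial cost finds a solution with negligible probability.
\end{enumerate}
\end{theorem}

By (ii), a constant-factor increase in either parameter makes the problem easy. The length of a query does not grow with $S$, so the width is not forced by the size of the query register.

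Theorem~\ref{thm:rom} concerns a search problem for a reason. By the recently proved Aaronson--Ambainis conjecture~\cite{Tur26}, the acceptance probability of a quantum query algorithm can be estimated classically on most inputs with polynomial overhead. With a promise on the input, we obtain a decision problem as well.

\begin{theorem}\label{thm:dec}
Let $\lambda$ be sufficiently large, and let $\lambda\le S\le2^\lambda$ and $\lambda^2\le D\le 2^\lambda$. There is an explicit partial Boolean function $F$ on $2^{\bigo(\lambda)}$ bits that one quantum circuit computes with $\bigo(S)$ qubits, $\bigo(D)$ rounds and $\poly(S,D)$ gates, whereas $\mathrm{Q}_{S,D}(F)\ge2^{\lambda/11}$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:sep}. They use the same gadget.

\paragraph{The lock.}
Fix integers $\lambda\ge2$ and $1\le S,D\le2^\lambda$. Let $n=100\lambda$, $\FF=\mathrm{GF}(2^n)$ and $k=\lceil S/\lambda\rceil$. Put $k_1=\dots=k_{\lambda+1}=k$, and continue with $k_{\ell+1}=\lceil k_\ell/2\rceil$ as long as $k_\ell>1$. Let $L$ be the last index, so that $k_L=1$ and $L\le2\lambda+1$. Layer $\ell$ has width $w_\ell=3k_\ell$. For $\ell<L$, fix a Cauchy matrix $M_\ell\in\FF^{w_{\ell+1}\times w_\ell}$. Every square submatrix of $M_\ell$ is invertible.

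A \emph{lock table} $H$ consists of functions $G_{j,d}:\FF\to\FF$ for $j\in[3k]$, $d\in[D]$, and functions $H_{\ell,j}:\FF\to\FF$ for $\ell\in[L]$, $j\in[w_\ell]$. It is evaluated in two stages. First, run $3k$ Feistel \emph{chains}:
\[
x_{j,0}=x_{j,1}=0,\qquad x_{j,d+1}=x_{j,d-1}+G_{j,d}(x_{j,d})\quad(d\in[D]).
\]
Then pass through the layers:
\[
a_{1,j}=x_{j,D+1},\qquad b_{\ell,j}=H_{\ell,j}(a_{\ell,j}),\qquad a_{\ell+1}=M_\ell b_\ell .
\]
We call $a_{\ell,j}$ a \emph{password}, and we call the cell $H_{L,1}(a_{L,1})$ the \emph{key cell}. The value $\Lock(H)$ is the first bit of the key cell.

For $z\in\oi^m$, let $\mathcal{D}_z$ be the distribution of $X=(H^1,\dots,H^m)$ in which the $H^i$ are independent, and $H^i$ is uniform among the lock tables with $\Lock(H^i)=z_i$.

\begin{theorem}\label{thm:sim}
Let $m\le2^\lambda$ and $0<\epsilon<1$. Let $\algo$ be an $(S,D)$-limited network of cost $1\le T<2^\lambda$ on $m$ lock tables. There is a randomized classical algorithm making $\bigo((T/\epsilon)^5)$ queries whose output on every $z\in\oi^m$ is within total variation distance $\epsilon$ of the output of $\algo$ on $X\sim\mathcal{D}_z$.
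\end{theorem}

The theorem is proved in Sections~\ref{sec:lock} and~\ref{sec:sim}. It applies to functions, relations and sampling problems alike. Taking $\epsilon=1/12$ and amplifying gives the following. (If the cost is at least $2^\lambda$, the bound is trivial.)

\begin{corollary}\label{cor:lift}
$\mathrm{Q}_{S,D}(f\circ\Lock)=\Omega(\mathrm{R}(f)^{1/5})$ for every partial Boolean function $f$ on at most $2^\lambda$ bits.
\end{corollary}

Sun and Zheng~\cite{SZ19} proposed the strategy of using a gadget to make a hybrid algorithm degenerate into a classical one. They carried it out for Simon's problem and one-query subroutines. Chen et al.~\cite[Remark C.23]{CCHL23} noted a generic transfer of classical lower bounds to noisy circuits.

\subsection{Notation and convention}

We write $[m]=\{1,\dots,m\}$, and $\mathrm{R}(f)$ for the bounded-error randomized query complexity of $f$. The symbol $\nm{\cdot}$ denotes the Euclidean norm of a vector or the operator norm of an operator. Circuits may use intermediate measurements and classical control.

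A \emph{cut} is a set of nodes that meets every path from the root to a leaf exactly once. For a cut $C$, let $\Hs_C=\bigoplus_{v\in C}\Hs_v$, where $\Hs_v=\bigotimes_p\Hs_{v,p}$. If a cut $C'$ lies at or below $C$, the network defines an isometry $\Hs_C\to\Hs_{C'}$. In particular, the probabilities $\nm{\psi_v}^2$ sum to $1$ over a cut, and to at most $T$ over all query nodes of a network of cost $T$.

\section{Opening one lock}\label{sec:lock}

This section concerns one processor and one lock. We show that the processor cannot query the key cell unless its measurement record depends strongly on the lock. Section~\ref{sec:lock.idea} explains the argument, and Section~\ref{sec:lock.proof} gives the proof.

\begin{theorem}\label{thm:trace}
Let $H$ be uniform among the lock tables with $\Lock(H)=z$, for a fixed bit $z$, and let all other cells of the input be fixed. Let $\algo$ be an $(S,D)$-limited network with one processor and cost at most $T<2^\lambda$ that makes no classical query to $H$. Let $N$ be the set of nodes at which the $t$th quantum query is made, for a fixed $t$. Let $P$ project the address register onto the key cell of $H$. Then for all weights $\mu_v\ge0$ that are independent of $H$ and sum to at most $1$,
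\[
\expt_H\sum_{v\in N}\sqrt{\mu_v}\,\nm{P\psi_v}\le2^{-9\lambda}.
\]
\end{theorem}

\subsection{Idea}\label{sec:lock.idea}

Consider first a classical algorithm with $S$ bits of memory. Say that it \emph{touches} a cell when it queries that cell. The memory is too short to hold $k$ passwords. In the $D$ rounds following a checkpoint, the algorithm cannot run a chain from its start and also use the result. So it touches fewer than $k$ of the relevant cells of layer $1$.

Over two such periods it touches fewer than $2k$ of those cells, and misses at least $k$. The missed values make any $k$ passwords of layer $2$ unpredictable. Hence it touches fewer than $k$ relevant cells of layer $2$ in the two periods. Each further layer doubles the time. This is the familiar reasoning about stacks of superconcentrators~\cite{LT82} and about pebbling with random oracles~\cite{DNW05}. The chains play their usual sequential role, as in~\cite{CFHL21,ACC23}.

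A quantum algorithm has no definite set of touched cells. We instead attach a switch to each relevant cell. ``Touching fewer than $k$ cells'' then means that the evolution is close to a polynomial of degree less than $k$ in the switches.

The main obstacle is the measurement record. It can hold every password, so the usual device of paying $2^S$ to forget the memory~\cite{BC82,KSW07} fails. We therefore measure errors in the seminorm $\sum_v\sqrt{\mu_v}\nm{\psi_v}$. A Cauchy--Schwarz inequality then replaces the true record by one drawn from $\mu$, which is independent of the lock. Only the $S$ qubits remain to be paid for.

After $\lambda$ doublings we are considering the whole computation, which starts with no memory. The narrowing layers then reduce ``fewer than $k$ cells'' to ``no cell.''

\subsection{Proof of Theorem~\ref{thm:trace}}\label{sec:lock.proof}

\paragraph{Switches.}
We sample $H$ as follows. Draw a uniform \emph{background} table. Independently, draw uniform words $x_{j,d}$ for $2\le d\le D+1$ and uniform words $b_{\ell,j}$, except that the first bit of $b_{L,1}$ is set to $z$. These determine the passwords. Now overwrite the cell $G_{j,d}(x_{j,d})$ with $x_{j,d-1}+x_{j,d+1}$, and the cell $H_{\ell,j}(a_{\ell,j})$ with $b_{\ell,j}$. We call these cells \emph{planted}. The evaluation of $\Lock$ reads each function at one point, determined by the preceding functions. So this procedure gives the required distribution. All expectations below are over it.

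Give each planted cell $H_{\ell,j}(a_{\ell,j})$ a switch $y_{\ell,j}\in\oi$. If the switch is off, the cell keeps its background value. Switches do not change the passwords. The true table has all switches on.

\paragraph{Segments.}
We modify the tree in two ways. First, for each $v\in N$, add a fresh register in the state $\ket0$ just before the round containing $v$. Let $v$ write its answer into this register, and turn the child of $v$ into a leaf of weight $\mu_v$. Give all other leaves weight $0$. For any node $u$, let $\mu_u$ be the total weight of the leaves at or below $u$.

Second, going down the tree, drop every checkpoint for which no quantum query has occurred since the last retained one. The network is still $(S,D)$-limited, and each path has at most $T+1\le2^\lambda$ checkpoints. Neither change affects $\nm{P\psi_v}$. Classical queries do not depend on $H$, so we regard them as measurement nodes.

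Let $C_e$ be the cut that takes the $(e+1)$st checkpoint on each path, or the leaf if there is none. Thus $C_0$ is the root and $C_{2^\lambda}$ is the set of leaves. For $e<e'$, the isometry $W(y):\Hs_{C_e}\to\Hs_{C_{e'}}$ is a \emph{segment} of \emph{length} $e'-e$. Put $\sigma(W)=1$ if $e=0$, and $\sigma(W)=2^{S/2}$ otherwise.

For $U\subseteq[w_\ell]$, define the finite difference
\[
\partial_{\ell,U}W(y)=\sum_{V\subseteq U}(-1)^{|U\setminus V|}\,W(y^{U\to V}),
\]
where $y^{U\to V}$ is $y$ with the layer-$\ell$ switches in $V$ turned on and those in $U\setminus V$ turned off.

\paragraph{Weighted norm.}
For $\psi\in\Hs_C$ and $B:\Hs_C\to\Hs_{C'}$, define
\[
\nm{\psi}_\mu=\sum_{v\in C}\sqrt{\mu_v}\,\nm{\psi_v},\qquad
\tn{B}=\sup_{\nm{\psi}\le1}\nm{B\psi}_\mu .
\]
Both are seminorms, and $\nm\psi_\mu\le\nm\psi$. Suppose that $B$ maps each $\Hs_v$ into the spaces of the nodes at or below $v$, as segments and their finite differences do. Let $B_v$ be its restriction to $\Hs_v$. Apply Cauchy--Schwarz first below each $v$ and then over $v$:
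\begin{equation}\label{eq:cs}
\nm{B\psi}_\mu\le\sum_{v\in C}\sqrt{\mu_v}\,\nm{B_v\psi_v}\le\Big(\sum_{v\in C}\mu_v\nm{B_v}^2\Big)^{1/2}\nm\psi .
\end{equation}
By the first inequality, segments are contractions for $\nm{\cdot}_\mu$. Hence $\partial_{\ell,U}W(y)$ stretches each of $\nm\cdot$ and $\nm\cdot_\mu$ by a factor of at most $2^{|U|}$.

We measure how far a segment is from having degree less than $r$ in layer $\ell$ by
\[
\varepsilon_\ell(W,r)=\max_{y,\ |U|\ge r}\ \expt\,\tn{\partial_{\ell,U}W(y)} .
\]
This quantity is nonincreasing in $r$. Put $\theta=2T\cdot2^{-n/2}\le2^{-48\lambda}$. We use three lemmas, which are proved at the end of the section.

\begin{lemma}\label{lem:guess}
Let $U\subseteq[w_\ell]$ with $|U|\ge k_\ell$. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $\ell=1$ and $W$ has length $1$, or
\item $\ell>1$ and at least $k_\ell$ switches of layer $\ell-1$ are off in $y$.
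\end{enumerate}
Then $\expt\tn{\partial_{\ell,U}W(y)}\le2^{6k_\ell}\sigma(W)\,\theta^{k_\ell}$.
\end{lemma}

\begin{lemma}\label{lem:double}
For consecutive segments $W_1$ and $W_2$,
\[
\varepsilon_\ell(W_2W_1,2k_\ell)\le2^{8k_\ell}\max\{\varepsilon_\ell(W_1,k_\ell),\varepsilon_\ell(W_2,k_\ell)\}.
\]
\end{lemma}

\begin{lemma}\label{lem:transfer}
For every segment $W$ and every $\ell<L$,
\[
\varepsilon_{\ell+1}(W,k_{\ell+1})\le2^{6k_\ell}\varepsilon_\ell(W,2k_\ell)+2^{12k_\ell}\sigma(W)\,\theta^{k_{\ell+1}}.
\]
\end{lemma}

\paragraph{Doubling the time.}
We claim that for $0\le h\le\lambda$, every segment $W$ of length $2^h$ satisfies
\[
\varepsilon_{h+1}(W,k)\le2^{15k(h+1)}\,2^{S/2}\theta^k .
\]
For $h=0$ this follows from Lemma~\ref{lem:guess}(a). For the inductive step, split a segment of length $2^{h+1}$ in half, and apply Lemmas~\ref{lem:double} and~\ref{lem:transfer} with $\ell=h+1$. The coefficient of $2^{S/2}\theta^k$ becomes at most $2^{14k}2^{15k(h+1)}+2^{12k}\le2^{15k(h+2)}$, as required.

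Now let $W$ be the whole computation, a segment of length $2^\lambda$. Since $S\le\lambda k$ and $\lambda\ge2$, the claim gives
\begin{equation}\label{eq:taper}
\varepsilon_\ell(W,k_\ell)\le2^{-10\lambda k_\ell}
\end{equation}
for $\ell=\lambda+1$.

\paragraph{Narrowing.}
For $\lambda+1\le\ell<L$ we have $\frac32k_{\ell+1}\le k_\ell\le2k_{\ell+1}$. Also $\sigma(W)=1$. If \eqref{eq:taper} holds for $\ell$, then Lemma~\ref{lem:transfer} gives
\[
\varepsilon_{\ell+1}(W,k_{\ell+1})\le2^{(9-15\lambda)k_{\ell+1}}+2^{(24-48\lambda)k_{\ell+1}}\le2^{-10\lambda k_{\ell+1}} .
\]
So \eqref{eq:taper} holds for $\ell=L$, where $k_L=1$.

Let $\psi$ be the final vector with all switches on. Let $\psi'$ be the final vector with only the switch of the key cell off. We have shown that $\expt\nm{\psi-\psi'}_\mu\le2^{-10\lambda}$.

On the children of nodes in $N$, let $\Pi$ project onto the states whose address is the key cell and whose fresh register holds $b_{L,1}$. On the other leaves let $\Pi=0$. Then $\nm{\Pi\psi}_\mu=\sum_{v\in N}\sqrt{\mu_v}\nm{P\psi_v}$. Moreover, $\Pi\psi'=0$ unless the background value of the key cell equals $b_{L,1}$, which has probability $2^{-n}$. Therefore
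\[
\expt\nm{\Pi\psi}_\mu\le2^{-10\lambda}+2^{-n}\le2^{-9\lambda}.
\]
This proves Theorem~\ref{thm:trace}, given the lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:guess}]
Write $w=w_\ell$ and $B=\partial_{\ell,U}W(y)$. If a node $v$ of the starting cut is a leaf, then $B_v=0$. Otherwise $\dim\Hs_v\le\sigma(W)^2$. Bound $\nm{B_v}^2$ by the sum of $\nm{B_v\phi}^2$ over an orthonormal basis of $\Hs_v$. Since $\mu$ is independent of the lock, \eqref{eq:cs} and Jensen's inequality reduce the lemma to proving
\begin{equation}\label{eq:fixed}
\big(\expt\nm{B\phi}^2\big)^{1/2}\le4^{w}\theta^{k_\ell}
\end{equation}
for every fixed unit vector $\phi$.

\emph{Two modes.} Fix one of the at most $2^w$ switch settings $y'$ that occur in $B$. Each index $j\in[w]$ can be in \emph{full} mode, in which its cells behave as $y'$ prescribes, or in \emph{muted} mode, defined as follows.
\begin{itemize}
\item In case (a), regard the planted cell of $H_{1,j}$ as position $D+1$ of chain $j$. During the $\rho$th round of the segment, the planted cells of a muted chain at positions greater than $\rho$ show their background values.
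\item In case (b), the planted cell of $H_{\ell,j}$ shows its background value.
\end{itemize}
In both cases the muted mode does not depend on $y'_{\ell,j}$. In case (a) this is because $\rho\le D$.

Cut the segment at its $t$th quantum query on each path, or at its end if the path has fewer. This writes it as $A_TO_T\cdots A_1O_1A_0$. The $A_t$ are isometries independent of the lock, and each $O_t$ is a direct sum of queries and identities. If exactly the indices in $V$ are in full mode, then the $t$th query operator is
\[
O_t^V=O_t^\varnothing+\sum_{j\in V}\Delta_{t,j},\qquad\nm{\Delta_{t,j}\xi}\le2\nm{P_{t,j}\xi}\quad\text{for all }\xi .
\]
Here $P_{t,j}$ projects onto the addresses of the planted cells that muting $j$ hides at that query.

\emph{Expansion.} Let $W^V_{s,t}$ be the evolution from just after $O_s$ to just before $O_t$, with the indices in $V$ in full mode. The values $s=0$ and $t=\infty$ denote the two ends of the segment. Telescoping gives
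\[
W^{[w]}_{s,\infty}=W^V_{s,\infty}+\sum_{t>s}\sum_{j\notin V}W^{[w]}_{t,\infty}\,\Delta_{t,j}\,W^V_{s,t}.
\]
Apply this to $W(y')=W^{[w]}_{0,\infty}$ with $V=\varnothing$. Then apply it to each new leftmost factor $W^{[w]}_{t,\infty}$, with $j$ added to $V$, and stop after $k_\ell$ applications.

A resulting term with $r<k_\ell$ factors $\Delta$ depends on at most $r$ switches of layer $\ell$. Such terms cancel in $\partial_{\ell,U}$. The remaining terms have the form
\begin{equation}\label{eq:term}
W^{[w]}_{t_{k_\ell},\infty}\,\Delta_{t_{k_\ell},j_{k_\ell}}\cdots\Delta_{t_2,j_2}\,W^{\{j_1\}}_{t_1,t_2}\,\Delta_{t_1,j_1}\,W^\varnothing_{0,t_1},
\end{equation}
with increasing $t_r$ and distinct $j_r$. Their number is at most $\binom{w}{k_\ell}k_\ell!\binom{T}{k_\ell}\le2^wT^{k_\ell}$.

Apply one such term to $\phi$, and let $\phi_r$ be the vector just before $\Delta_{t_r,j_r}$. We show that
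\begin{equation}\label{eq:one}
\expt\nm{P_{t_r,j_r}\phi_r}^2\le2^{-n}\expt\nm{\phi_r}^2 .
\end{equation}
It follows that \eqref{eq:term}, applied to $\phi$, has root-mean-square norm at most $(2\cdot2^{-n/2})^{k_\ell}$. The triangle inequality over the terms and the settings $y'$ then gives \eqref{eq:fixed}.

\emph{Proof of \eqref{eq:one} in case (b).} Choose $k_\ell$ switches of layer $\ell-1$ that are off. Condition on all the sampled data except the corresponding words $b_{\ell-1,j}$. Every square submatrix of $M_{\ell-1}$ is invertible, so the passwords $a_{\ell,j_1},\dots,a_{\ell,j_{k_\ell}}$ are independent and uniform. The unconditioned words affect the queries only through the passwords of the layer-$\ell$ indices in full mode. Thus $\phi_r$ is a function of $a_{\ell,j_1},\dots,a_{\ell,j_{r-1}}$. It is independent of $a_{\ell,j_r}$, which gives \eqref{eq:one}.

\emph{Proof of \eqref{eq:one} in case (a).} Put $j=j_r$, and consider the component of $\phi_r$ at a query node lying in round $\rho$. Chain $j$ has been muted so far. Hence the vector at the start of this round depends on that chain only through $x_{j,0},\dots,x_{j,\rho}$.

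The earlier operators of the current round act on registers disjoint from each other and from the present query. Each is either a unitary query or a factor $\Delta$ of another chain. Deleting the unitary ones does not change the squared norm carried by any address of the present query. These squared norms are therefore independent of the uniform words $x_{j,d}$ with $d>\rho$. Over the choice of those words, any given address is a hidden planted cell of chain $j$ with probability at most $2^{-n}$. Summing over addresses and nodes gives \eqref{eq:one}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:double}]
Let $|U|\ge2k_\ell$ and $y^0=y^{U\to\varnothing}$. Multiply the multilinear expansions of $W_2$ and $W_1$ in the switches of $U$. This gives
\[
\partial_{\ell,U}(W_2W_1)(y)=\sum_{U_1\cup U_2=U}\partial_{\ell,U_2}W_2(y^0)\;\partial_{\ell,U_1}W_1(y^0).
\]
There are at most $3^{w_\ell}$ terms, and in each one $|U_1|\ge k_\ell$ or $|U_2|\ge k_\ell$. If $|U_2|\ge k_\ell$, use that the right factor stretches $\nm\cdot$ by at most $2^{w_\ell}$. Otherwise use that the left factor stretches $\nm\cdot_\mu$ by at most $2^{w_\ell}$. The lemma follows because $6^{w_\ell}\le2^{8k_\ell}$.
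\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Fix $y$ and $U'\subseteq[w_{\ell+1}]$ with $|U'|\ge k_{\ell+1}$. Let $Y$ be the set of layer-$\ell$ switches that are on in $y$, and let $y^0$ be $y$ with all of them turned off. M\"obius inversion gives
\[
\partial_{\ell+1,U'}W(y)=\sum_{U\subseteq Y}\partial_{\ell,U}\,\partial_{\ell+1,U'}W(y^0),
\]
a sum of at most $2^{3k_\ell}$ terms. If $|U|\ge2k_\ell$, expand $\partial_{\ell+1,U'}$. This bounds the expected seminorm of the term by $2^{3k_\ell}\varepsilon_\ell(W,2k_\ell)$.

If $|U|<2k_\ell$, expand $\partial_{\ell,U}$ instead. In each of the resulting settings, more than $k_\ell\ge k_{\ell+1}$ switches of layer $\ell$ are off. Lemma~\ref{lem:guess}(b) bounds the expected seminorm of the term by $2^{3k_\ell}2^{6k_{\ell+1}}\sigma(W)\theta^{k_{\ell+1}}$. Summing over $U$ proves the lemma.
\end{proof}

\section{Classical simulation of hybrid networks}\label{sec:sim}

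We now pass to many locks and many processors. Section~\ref{sec:sim.idea} outlines the simulation, and Section~\ref{sec:sim.proof} proves Theorem~\ref{thm:sim}.

\subsection{Idea}\label{sec:sim.idea}

By Theorem~\ref{thm:trace}, a processor reaches the key cell of a lock only if the measurement record depends noticeably on that lock. Messages from other processors cannot help it unless they too depend noticeably on the lock. The hybrid argument of Bennett et al.~\cite{BBBV97} shows that a typical record depends noticeably on only $\poly(T)$ locks. So, conditioned on the record, a query has almost all of its key-cell amplitude on a few locks.

A classical algorithm would like to query $z_i$ for those locks and ignore the rest. However, it must identify them from its own approximation of the state. If it simply deletes small components, the natural error bound grows by a constant factor at every step. We use soft thresholding instead, as in sparse recovery~\cite{DDD04}, and shorten \emph{every} key-cell component by the same small amount. The error then grows additively, at a rate that depends only on the sparsity of the true state.

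\subsection{Proof of Theorem~\ref{thm:sim}}\label{sec:sim.proof}

Before its first query, a processor has an input-independent state. We can replace its earlier operations by coin flips and prepare that state when it is first needed. Numbering the processors on each path in the order of their first queries, we may therefore assume that there are at most $T$ of them.

At a query node, let $P_i$ project onto the address of the key cell of $H^i$. For a classical query, $P_i$ is the identity or zero. The $P_i$ are mutually orthogonal. Put
\[
\Lambda_v=\sum_{i\in[m]}\nm{P_i\psi_v(X)} .
\]
The following lemma is proved at the end of the section.

\begin{lemma}\label{lem:sparse}
For every $z$, we have $\expt_{X\sim\mathcal{D}_z}\sum_v\Lambda_v^2\le67T^4$, where $v$ ranges over the query nodes.
\end{lemma}

\paragraph{The classical algorithm.}
Sample tables from $\mathcal{D}_{0^m}$. Let $X$ be obtained from them by flipping the first bit of the key cell of $H^i$ whenever $z_i=1$. Then $X\sim\mathcal{D}_z$. Without making a query, the algorithm knows every $P_i$, and all of $X$ outside the key cells.

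Let $\eta=\epsilon^2/(272\,T^{5/2})$. Define vectors $\phi_v\in\Hs_v$, starting from $\phi_{\rm root}=\psi_{\rm root}$. At a measurement node $v$, put $\phi_u=K_u\phi_v$ for each child $u$. At a query node $v$ with child $u$, put
\[
\tau_v=\eta\nm{\phi_v},\qquad I_v=\{i:\nm{P_i\phi_v}>\tau_v\}.
\]
Shorten each component $P_i\phi_v$ with $i\in I_v$ by $\tau_v$, keeping its direction. Delete each component $P_i\phi_v$ with $i\notin I_v$. Leave the rest of $\phi_v$ unchanged. Apply the query to the result to obtain $\phi_u$. This computation needs only the bits $z_i$ with $i\in I_v$.

The algorithm walks down the tree. At a query node $v$ it queries these bits. From any node $v$ it moves to a child $u$ with probability $\nm{\phi_u}^2/\nm{\phi_v}^2$, and it aborts with the remaining probability. At a leaf it outputs the label. For fixed tables, it reaches $v$ with probability $\nm{\phi_v}^2$.

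\paragraph{Number of queries.}
Shortening a component of length greater than $\tau_v$ lowers its squared length by at least $\tau_v^2$. So $\eta^2\nm{\phi_v}^2|I_v|\le\nm{\phi_v}^2-\nm{\phi_u}^2$. The right-hand sides sum to the probability of aborting. Hence the expected number of queries is $\sum_v\nm{\phi_v}^2|I_v|\le\eta^{-2}$.

\paragraph{Error.}
Let $a=P_i\phi_v$ and $b=P_i\psi_v$, and write $a=a'+r$, where $a'$ is the part that is kept. Then $\nm r\le\tau_v$ and $\langle r,a'\rangle\ge0$. Therefore
\[
\nm{a-b}^2=\nm{a'-b}^2+2\,\mathrm{Re}\langle r,a'-b\rangle+\nm r^2\ge\nm{a'-b}^2-2\tau_v\nm b .
\]
Sum this over $i$. A query node thus increases the squared distance between $\phi$ and $\psi$ by at most $2\tau_v\Lambda_v$. A measurement node preserves the total squared distance. It follows that
\[
E:=\sum_{v\text{ leaf}}\nm{\phi_v-\psi_v}^2\le2\eta\sum_{v\text{ query}}\nm{\phi_v}\Lambda_v\le2\eta\sqrt T\Big(\sum_{v\text{ query}}\Lambda_v^2\Big)^{1/2}.
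\]
Lemma~\ref{lem:sparse} gives $\expt E\le17\eta T^{5/2}=\epsilon^2/16$.

For fixed tables, the total variation distance between the two outputs is at most
\[
\sum_{v\text{ leaf}}\big|\nm{\phi_v}^2-\nm{\psi_v}^2\big|\le2\sqrt E .
\]
Its average over the tables is at most $\epsilon/2$. Finally, stop the algorithm if it exceeds $2\eta^{-2}/\epsilon=\bigo((T/\epsilon)^5)$ queries. By Markov's inequality this adds at most $\epsilon/2$ to the distance. This proves Theorem~\ref{thm:sim}, given the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $X^{-i}$ be $X$ with $H^i$ replaced by zeros. For a query node $v$ with owner $p$, write $\psi_v=\psi_{v,p}\otimes\chi_v$, where $\chi_v$ is the state of the other processors. Define
\[
s_v=\nm{\psi_v(X)},\qquad s_v^i=\nm{\psi_v(X^{-i})},\qquad\tilde s_v^i=\nm{\psi_{v,p}(X)}\,\nm{\chi_v(X^{-i})}.
\]
Say that lock $i$ is \emph{exposed} at $v$ if $\min\{s_v^i,\tilde s_v^i\}<s_v/2$, or if the path up to and including $v$ contains a classical query to $H^i$. Let $J_v$ be the set of exposed locks.

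\emph{Few locks are exposed.} Fix $X$. Let $N_t$ be the set of nodes making the $t$th query, and let $\Pi_i$ project onto the addresses in $H^i$. Let $\psi^{(i)}$ be a run in which some of the processors see $X^{-i}$ and the rest see $X$. The hybrid argument~\cite{BBBV97}, followed by Cauchy--Schwarz, gives
\[
\sum_{v\in N_t}\nm{\psi_v-\psi^{(i)}_v}^2\le\bigg(2\sum_{t'<t}\Big(\sum_{u\in N_{t'}}\nm{\Pi_i\psi_u}^2\Big)^{1/2}\bigg)^2\le4T\sum_{u\text{ query}}\nm{\Pi_i\psi_u}^2 .
\]
Summing over $i$ and $t$ gives at most $4T^3$.

We apply this at most $T+1$ times: once with all processors seeing $X^{-i}$, and once for each $p$ with all processors except $p$ seeing $X^{-i}$. The norms at $v$ in these runs include $s_v^i$ and $\tilde s_v^i$. Whenever $\nm{\psi_v^{(i)}}<s_v/2$, we have $s_v^2\le4\nm{\psi_v-\psi_v^{(i)}}^2$. Classical queries expose at most $T$ further locks at each node. Hence
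\begin{equation}\label{eq:few}
\sum_vs_v^2|J_v|\le16T^3(T+1)+T^2\le33T^4 .
\end{equation}

\emph{The other locks stay closed.} Fix a lock $i$, a processor $p$ and the tables other than $H^i$. We construct a network $\algo_{i,p}$ whose only processor is $p$. Replace each node of another processor by a coin flip, using the transition probabilities that this processor has on input $X^{-i}$. (Probabilities conditioned on an impossible history are chosen arbitrarily.) Turn every node that makes a classical query to $H^i$ into a leaf.

The network $\algo_{i,p}$ is $(S,D)$-limited and does not depend on $H^i$. Its vector at a surviving query node $v$ of $p$ is
\[
\tilde\psi_v^i=\nm{\chi_v(X^{-i})}\;\psi_{v,p}(X).
\]
The weights $\mu_v=(s_v^i)^2$ are independent of $H^i$. They sum to at most $1$ over the nodes at which $p$ makes its $t$th quantum query. Theorem~\ref{thm:trace} therefore bounds the expected sum of $s_v^i\nm{P_i\tilde\psi_v^i}$ over these nodes by $2^{-9\lambda}$.

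Suppose that $i\notin J_v$ and $P_i\psi_v\ne0$. Then $v$ is a quantum query node that survives in $\algo_{i,p}$, where $p$ is its owner. We also have $s_v\le2s_v^i$ and $\nm{\chi_v(X)}\le2\nm{\chi_v(X^{-i})}$. Thus $s_v\nm{P_i\psi_v}\le4s_v^i\nm{P_i\tilde\psi_v^i}$. Summing over $i$, $p$ and $t$ gives
\begin{equation}\label{eq:closed}
\expt\sum_vs_v\sum_{i\notin J_v}\nm{P_i\psi_v}\le4mT^2\,2^{-9\lambda}.
\end{equation}

By orthogonality, the exposed locks contribute at most $\sqrt{|J_v|}\,s_v$ to $\Lambda_v$, and the others contribute at most $\sqrt m\,s_v$. So
\[
\Lambda_v^2\le2s_v^2|J_v|+2\sqrt m\,s_v\sum_{i\notin J_v}\nm{P_i\psi_v}.
\]
By \eqref{eq:few} and \eqref{eq:closed}, the expected sum is at most $66T^4+8m^{3/2}T^22^{-9\lambda}\le67T^4$.
\end{proof}

\section{Separation between hybrid networks and quantum computers}\label{sec:sep}

Section~\ref{sec:sep.idea} describes how a sufficiently large processor uses the locks. Section~\ref{sec:sep.proof} proves the two separations, and Section~\ref{sec:sep.disc} discusses what remains open.

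\subsection{Idea}\label{sec:sep.idea}

Take a problem with a superpolynomial quantum speedup, and hide each input bit behind a lock. Theorem~\ref{thm:sim} removes the speedup for limited networks. It remains to evaluate a lock in superposition without storing all of its layers, which would cost a factor of $\lambda$ in width. The Feistel chains can be run in place. For the layers we use measurement-based uncomputation, also known as spooky pebbling~\cite{Gid19,KSS25}.

\subsection{Proofs of Theorems~\ref{thm:rom} and~\ref{thm:dec}}\label{sec:sep.proof}

\begin{lemma}\label{lem:honest}
For $m\le2^\lambda$, the map $\ket i\ket c\mapsto\ket i\ket{c\oplus\Lock(H^i)}$ can be implemented exactly with $\bigo(S+\lambda)$ qubits, $\bigo(D+\lambda^2)$ rounds and $\poly(S,D,\lambda)$ gates. All work qubits end in the state $\ket0$.
\end{lemma}

\begin{proof}
An address has $\bigo(\lambda)$ bits, so $3k$ parallel queries need $\bigo(k\lambda)=\bigo(S+\lambda)$ qubits. Querying $G_{j,d}$ at $x_{j,d}$, with $x_{j,d-1}$ in the answer register, replaces the latter by $x_{j,d+1}$. Thus $D$ rounds compute $a_1$ in place. We keep it until the end, and then run the chains backward.

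Given $a_\ell$, we can add $a_{\ell+1}$ to another register in two rounds: fetch $b_\ell$, add $M_\ell b_\ell$, and erase $b_\ell$. We can also \emph{release} a register holding $a_\ell$ by measuring it in the Hadamard basis and resetting it. The outcome $r_\ell$ is a uniform bit string. Since $a_\ell$ is a function of $i$, the only effect on the state is the phase $(-1)^{r_\ell\cdot a_\ell}$. The next time $a_\ell$ is present, we cancel this phase with Pauli $Z$ gates.

A \emph{sweep to height $h$} computes $a_2,\dots,a_h$ in turn, and cancels the pending phase of each when it appears. For $2\le\ell\le h-2$, it releases $a_\ell$ once $a_{\ell+1}$ has been computed. At the top it erases $a_h$ using $a_{h-1}$, and then releases $a_{h-1}$ if $h\ge3$. A sweep uses two layer registers and $\bigo(h)$ rounds. If no phase above layer $h$ was pending before it, then no phase above layer $h-1$ is pending after it.

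Perform sweeps to heights $L,L-1,\dots,2$. At the top of the first sweep, fetch the key cell, add its first bit to $c$, and erase the fetched word. After the last sweep no phase is pending. The sweeps take $\bigo(L^2)=\bigo(\lambda^2)$ rounds in total.
\end{proof}

We use the following theorem, stated for a Boolean oracle.

\begin{theorem}[Yamakawa and Zhandry~\cite{YZ24}]\label{thm:yz}
There are a polynomial $\nu$, a deterministic classical polynomial-time verifier and a quantum polynomial-time prover, both with access to a uniformly random $z:\oi^{\nu(\kappa)}\to\oi$, such that the prover's classical output is accepted except with negligible probability. The output of any classical algorithm making $\poly(\kappa)$ queries to $z$, whatever its running time, is accepted with negligible probability.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rom}]
Let $m=2^{\nu(\kappa)}$ and $\lambda=\nu(\kappa)+\kappa$. Every fixed polynomial in $\kappa$ is eventually smaller than $2^\lambda$. Read the random oracle as $m$ lock tables, with addresses and words of length $\bigo(\lambda)$. Unused cells are independent of the locks and can be fixed by averaging. Choose $\pi$ to exceed these lengths, $\lambda^2$, and the number of qubits used by the prover of Theorem~\ref{thm:yz}.

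The bits $z_i=\Lock(H^i)$ are independent and uniform. Conditioned on $z$, the tables have distribution $\mathcal{D}_z$. A solution is a string that the verifier of Theorem~\ref{thm:yz} accepts relative to $z$.

Each $z_i$ is computable classically in polynomial time, which proves (i). For (ii), run the prover and answer its queries one at a time using Lemma~\ref{lem:honest}. This takes $\bigo(S)$ qubits. Between two such evaluations the algorithm holds at most $\pi(\kappa)\le S$ qubits, and each evaluation takes $\bigo(D)$ rounds.

For (iii), suppose that a limited network of polynomial cost succeeds with probability at least $\kappa^{-c}$ for infinitely many $\kappa$. Apply Theorem~\ref{thm:sim} with $\epsilon=\kappa^{-c}/2$. We obtain a classical algorithm that makes polynomially many queries to $z$ and succeeds with probability at least $\kappa^{-c}/2$ for those $\kappa$. This contradicts Theorem~\ref{thm:yz}.
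\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Let $\For_m$ be the Forrelation function on $m=2^\lambda$ bits. Aaronson and Ambainis~\cite{AA18} showed that it can be computed with bounded error using $\bigo(1)$ quantum queries, $\bigo(\lambda)$ qubits and $\poly(\lambda)$ gates, while $\mathrm{R}(\For_m)=\Omega(\sqrt m/\log m)$. Take $F=\For_m\circ\Lock$, whose input has $2^{\bigo(\lambda)}$ bits. Lemma~\ref{lem:honest} gives the upper bound. Corollary~\ref{cor:lift} gives $\mathrm{Q}_{S,D}(F)=\Omega(2^{\lambda/10}/\lambda^{1/5})$, which exceeds $2^{\lambda/11}$ for large $\lambda$.
\end{proof}

\subsection{Discussion}\label{sec:sep.disc}

\paragraph{The exponent.}
The fifth power in Theorem~\ref{thm:sim} is harmless for superpolynomial speedups, but it does not rule out Grover-type speedups. We do not know whether the loss can be made linear.

\paragraph{Quantum links.}
Lemma~\ref{lem:sparse} uses the fact that, conditioned on the record, the processors are in a product state. Some restriction of this kind is necessary, because freely shared entanglement would let them teleport their registers and act as one machine. It would be interesting to determine how much entanglement between processors is needed.

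\paragraph{Removing the oracle.}
The problem in Theorem~\ref{thm:rom} uses only an unstructured oracle. Replacing it by a cryptographic hash function gives a concrete candidate for Question~\ref{q:main}. The soundness of that replacement is a heuristic, and our results do not settle the unrelativized conjectures of Jozsa or of Sun and Zheng.

\end{document}
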